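\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{times}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sB}{\mathcal{B}}
\newcommand{\sD}{\mathcal{D}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sS}{\mathcal{S}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Frac}{\operatorname{Frac}}
\renewcommand{\phi}{\varphi}

\swapnumbers
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\prf}{\noindent{\bf Proof. }}
\renewcommand{\qed}{\hfill$\square$\medskip}

\begin{document}

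\title[A uniform Sen theorem in characteristic $p$]
{Ramification filtrations and a uniform Sen theorem for coefficients of
characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section*{Introduction}

We prove an analogue of Sen's theorem on higher ramification groups, with
absolute constants, for Galois representations whose coefficient ring has
characteristic $p$.

\subsection{}
Let $K$ be a complete discretely valued field of characteristic $0$, with
perfect residue field $k$ of characteristic $p$ and absolute ramification
index $e$. The image of a continuous representation $\rho:G_K\to\GL_d(\Z_p)$
is filtered in two ways, by congruence subgroups and by ramification groups.
Serre conjectured \cite{SeP}, and Sen proved \cite{Sen}, that on inertia the
two filtrations agree up to a bounded shift. In particular, if inertia has
infinite image, the last upper ramification break of $\rho \bmod p^N$ is
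$eN+O(1)$. This is what makes the field of norms available for $p$-adic Lie
extensions \cite{Wi}. It is also what allows Hajir and Maire \cite{HM} to carry
the tame Fontaine--Mazur conjecture over to wild ramification of bounded depth.

Now replace $\Z_p$ by $\F_p[[T]]$, or by any complete noetherian local
$\F_p$-algebra $R$ with finite residue field. Such coefficients occur in the
special fibres of deformation rings, in Hida families modulo $p$, and in
Boston's form of the Fontaine--Mazur conjecture \cite{Bo}. Sen's argument gives
nothing here. It applies class field theory to abelian subquotients of large
exponent, and the corresponding subquotients of $\GL_d(\F_p[[T]])$ are killed
by $p$. Moreover the literal analogue of his statement is false: inertia can
have infinite image while the ramification stays bounded (\ref{examples}). To
our knowledge, the problem of comparing the two filtrations has remained open
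for $d\geq2$.

\medskip
The answer is that the comparison holds for the powers of a suitable ideal,
which need not be the maximal one. Put $K_0=W(k)[1/p]$, and let $G^n$ be the
$n$-th ramification group of $G_{K_0}$ in the upper numbering. For integers
$n\geq\log_pe+11$ it lies in $G_K$ (\ref{residual}), and there it is the
ramification group of index $en-c_K$, where $c_K\geq0$ depends only on $K$.
For a continuous $\rho:G_K\to\GL_d(R)$, let
\[I_n\subset R\]
be the ideal generated by the entries of the matrices $\rho(g)-1$, $g\in G^n$.

\begin{thm}\label{main}
Suppose that the maximal ideal of $R$ can be generated by $r\geq1$ elements.
For all integers $n\geq\log_p(de)+22$ and $j\geq0$,
\[I_n^{\,r\,p^{j+22}}\ \subset\ I_{n+j}\ \subset\ I_n^{\,\lceil p^{j-10}\rceil}.\]
\end{thm}

Thus a single ramification group determines the size of all the higher ones.
There is no hypothesis on $p$, on the residual representation or on the image
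of $\rho$, and $R$ may be artinian. The constants $10$ and $22$ have not been
optimized, but neither the term $\log_pd$ nor the factor $r$ can be removed
(\ref{examples}).

\subsection{}
The two inclusions are of different natures. The second is an upper bound for
ramification, and such bounds have a long history. Fontaine's method \cite{Fo}
has been adapted to $\phi$-modules of finite height by several authors, see
\cite{CL}, \cite{EG}, \cite{Cou}. We combine it with an effective form, for
unipotent representations, of the estimates of Herr \cite{He} and
Cherbonnier--Colmez \cite{CC} for $\gamma-1$ on the kernel of $\psi$. The
closest earlier results on this side are the overconvergence theorems of
Bellovin \cite{Be} and Porat \cite{Po}, which allow coefficients of
characteristic $p$. (The analogues of Sen's theorem in \cite{KM} concern a
different situation, with a base field of characteristic $p$ and $p$-adic
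coefficients.)

The first inclusion is a lower bound, and is the main point of the paper. It
says that a congruence satisfied by $G^{n+j}$ forces one for the larger group
$G^n$. This can only be true because the rank is fixed. To make use of the
rank, we treat the $(\phi,\Gamma)$-module of $\rho$ as a difference module over
a valued field. An argument in the manner of Dwork--Robba \cite{DR} and
Christol--Dwork \cite{CD} turns an asymptotic bound on the powers of $\gamma-1$
into an exact one, in which the only loss is $d-1$ in the exponent
(\ref{CH}). From this we get a bound on $\psi$ that does not depend on $\rho$,
and then a lattice of bounded height.

\subsection{}
In the form that Sen gave to his theorem, the result becomes an alternative.
Let $\m$ be the maximal ideal of $R$ and $K_N$ the field cut out by
$\rho\bmod\m^N$. Let $u_N$ be the last upper ramification break of $K_N/K$, and
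put $n_0=\lceil\log_p(de)\rceil+22$.

\begin{thm}\label{gap}
If $I_{n_0}$ is nilpotent, the breaks $u_N$ are bounded; if in addition $R$ is
reduced, then $u_N<en_0$ for all $N$. If $I_{n_0}$ is not nilpotent, then
\[u_N=e\log_pN+O(1),\qquad v_p(\mathfrak d_{K_N/K})=\log_pN+O(1),\]
where $\mathfrak d$ denotes the different and $v_p(p)=1$.
\end{thm}

So no intermediate rate of growth occurs. For a finitely ramified
representation of $G_\Q$ over $\F_p[[T]]$, for instance, the root discriminant
of the field cut out modulo $T^N$ is either bounded or of exact order $N$
(\ref{global}).

\subsection{}
Sections \ref{s1} and \ref{s2} set up the tools. The upper bound is proved in
\S\ref{s3} and the lower bound in \S\ref{s4}. In \S\ref{s5} we deduce the two
theorems, draw some consequences and give examples. An appendix recalls
Fontaine's argument in the form we need.

\section{Ramification filtrations and the field of norms}\label{s1}

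\subsection{Conventions}
Ramification groups are numbered as in \cite[IV]{SeCL}. They do not change when
a field is replaced by the completion of its maximal unramified extension.
\emph{Until the end of \S\ref{s4} we assume that $k$ is algebraically closed},
and we put $G=G_{K_0}$. The subgroups $G^n$, $n\geq1$, are closed, normal and
pro-$p$. All representations are continuous.

Let $\chi:G\to\Z_p^\times$ be the cyclotomic character and $H$ its kernel. For
integers $n\geq1$ one has $\chi(G^n)=1+p^n\Z_p$, and the Herbrand function of
$K_0(\mu_{p^\infty})/K_0$ takes the value $p^n-1$ at $n$ \cite[IV, \S4]{SeCL}.
We write $\Psi$ for Herbrand functions (from the upper to the lower numbering)
and reserve $\psi$ for the operator of \ref{psi}.

\subsection{The field of norms}\label{norms}
Let $E=k((t))$, let $E^s$ be a separable closure of $E$, and let $v$ be the
valuation of $E^s$ with $v(t)=1$. We use the following results of Fontaine and
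Wintenberger \cite[\S\S3.2, 3.3]{Wi}.

The group $G$ acts on $E^s$ by isometric $k$-automorphisms, with
$g(1+t)=(1+t)^{\chi(g)}$, and this action identifies $H$ with $\Gal(E^s/E)$.
It respects ramification, in the sense that for every integer $n\geq1$:

\medskip
$N_1)$\quad $H\cap G^n=\Gal(E^s/E)^{p^n-1}$;

$N_2)$\quad if $G'$ is an open normal subgroup of $G$, if
$E'=(E^s)^{H\cap G'}$, and if $\pi$ is a uniformizer of $E'$, then
\[[E':E]\;v(g\pi/\pi-1)\geq\Psi_{E'/E}(p^n-1)\qquad(g\in G^n).\]

For an integer $a\geq1$, put $E_a=(E^s)^{H\cap G^a}$. This field is stable
under $G$. It is the union of the fields $E'$ attached to the subgroups
$G'\supset G^a$. If $E'\subset E_a$ is finite and Galois over $E$, then by
$N_1)$ its upper breaks are less than $p^a-1$. Hence
\begin{equation}\label{herbrand}
v(\mathfrak d_{E'/E})\leq p^a,\qquad
\Psi_{E'/E}(p^n-1)\geq[E':E]\,(p^n-p^a)\quad(n\geq a).
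\end{equation}

\begin{lemma}\label{gain}
If $n\geq a$, $g\in G^n$ and $y\in E_a$, then $v(gy-y)\geq v(y)+p^n-p^a$.
\end{lemma}

\prf For a uniformizer $\pi$ of a field $E'\subset E_a$ as in $N_2)$, this
follows from $N_2)$ and \eqref{herbrand}. It extends to all $y\in E'=k((\pi))$
because $g$ is continuous and $k$-linear.\qed

\subsection{Period matrices}
The valuation of a vector or of a matrix is the minimum of the valuations of
its entries. We write $\phi$ for the $p$-th power map of $E^s$, applied
entrywise.

Let $(W,\rho)$ be a finite-dimensional representation of $G$ over $\F_p$, with
a chosen basis. The group $G$ acts isometrically on $W\otimes E^s$ by
$g\cdot x=\rho(g)g(x)$, and this action commutes with $\phi$. We let $G$ act on
matrices column by column. By Hilbert's Theorem 90, an $E$-basis of
\[D(W)=(W\otimes E^s)^H\]
is an $E^s$-basis of $W\otimes E^s$. Both of our bounds will be obtained from
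the following criterion.

\begin{prop}\label{criterion}
Let $a,b,n$ be integers with $1\leq a\leq b$ and $n\geq b+4$. Let $U$ be an
invertible matrix over $E^s$ such that $g\cdot U=U$ for $g\in H\cap G^a$, and
put $P=U^{-1}\phi(U)$. Suppose that
\[v(P)\geq-p^b,\qquad v(P^{-1})\geq-p^b.\]
Then $v(U^{\pm1})\geq-p^b$. Suppose further that there is $\gamma\in G^a$ such
that $\chi(\gamma)$ generates $1+p^n\Z_p$ topologically and
$v(\gamma\cdot U-U)>p^b$. Then $G^n$ acts trivially on $W$.
\end{prop}

\prf From $\phi(U)=UP$ and $\phi(U^{-1})=P^{-1}U^{-1}$ we get
$(p-1)v(U^{\pm1})\geq-p^b$, which gives the first assertion.

The stabilizer of $U$ in $H$ is open and contains $H\cap G^a$. It therefore
contains $\Gal(E^s/E')$ for some finite Galois extension $E'\subset E_a$ of
$E$, and the entries of $P$ lie in $E'$. Put $l=\lceil p^b/(p-1)\rceil$. The
matrix $P'=t^{(p-1)l}P$ attached to $t^lU$ satisfies $v(P')\geq0$ and
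$v(P'^{-1})\geq-3p^b$. By \ref{fontaine}, the group $\Gal(E^s/E')^u$ acts
trivially on $W$ for $u>6p^b[E':E]$. Now $N_1)$ and \eqref{herbrand} show that
$H\cap G^{b+3}$ is such a group, because $p^{b+3}-p^a>6p^b$. So
$H\cap G^{b+3}$ acts trivially on $W$, and the entries of $U$ lie in $E_{b+3}$.

Choose $g\in G^n$ with $\chi(g)=\chi(\gamma)$. Then
$\gamma^{-1}g\in H\cap G^a$, so $g\cdot U=\gamma\cdot U$. By \ref{gain},
\[v(g(U)-U)\geq-p^b+p^n-p^{b+3}>p^b.\]
It follows that
\[\rho(g)-1=\bigl((\gamma\cdot U-U)+(U-g(U))\bigr)\,g(U)^{-1}\]
has positive valuation. Its entries lie in $\F_p$, so it is zero. Finally,
$G^n$ is topologically generated by $g$ and $H\cap G^n$.\qed

\section{Two lemmas on semilinear isometries}\label{s2}

By a \emph{valued space} over a real-valued field $(\sF,v)$ we mean an
$\sF$-vector space $M$ with a map $v:M\to\R\cup\{\infty\}$, infinite only at
$0$, such that $v(x+y)\geq\min(v(x),v(y))$ and $v(ax)=v(a)+v(x)$.

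\subsection{Separation of approximate eigenvectors}

\begin{lemma}\label{vandermonde}
Let $\gamma\in G$ satisfy $\chi(\gamma)=1+p^n\omega$, with $n\geq1$ and
$\omega\in\Z_p^\times$. Let $M$ be a valued space over $E$ on which $\gamma$
acts by a semilinear isometry. Let $y_0,\dots,y_{p-1}\in M$ be such that
\[v(\gamma y_i-y_i)>v(y_i)+(p-1)p^n\]
whenever $y_i\neq0$, and put $x=\sum(1+t)^iy_i$. Then
$v(y_i)\geq v(x)-(p-1)p^n$ for all $i$.
\end{lemma}

\prf We may assume that $\mu=\min v(y_i)$ is finite. Write $\equiv$ for
congruence modulo the elements of valuation $>\mu+(p-1)p^n$. Put
$z_i=(1+t)^iy_i$ and $\zeta=(1+t)^{p^n\omega}$. The hypothesis gives
$\gamma z_i\equiv\zeta^iz_i$. Since $v(\gamma\zeta-\zeta)=p^{2n}>(p-1)p^n$, we
get $\gamma^lz_i\equiv\zeta^{il}z_i$ for all $l\geq0$.

Choose $i$ with $v(y_i)=\mu$, and write
$\prod_{j\neq i}(X-\zeta^j)=\sum c_lX^l$, where $0\leq j<p$. The $c_l$ lie in
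$k[[t]]$, and
\[\sum_l c_l\,\gamma^lx\equiv\prod_{j\neq i}(\zeta^i-\zeta^j)\,z_i.\]
The right side has valuation exactly $\mu+(p-1)p^n$, so the left side does too.
But the left side has valuation at least $v(x)$.\qed

\subsection{From asymptotic bounds to exact bounds}
The next lemma is a difference analogue of the effective bounds of \cite{DR}.
As in \cite{CD}, the proof compares a spectral radius with the Newton polygon
of a cyclic vector.

Let $(\sF,v)$ be a real-valued field and let $\lambda>0$. Let $\gamma$ be an
automorphism of $\sF$ such that $v(\gamma a-a)\geq v(a)+\lambda$ for all $a$.
Let $M$ be a valued space of dimension $d$ over $\sF$, on which $\gamma$ acts
by a semilinear isometry. Put $\delta=\gamma-1$. We do not assume that $\sF$ is
complete, but we do assume:

\medskip
$(*)$\quad for some basis of $M$, the valuation of a nonzero vector differs by
a bounded amount from the minimum of the valuations of its coordinates.

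\medskip\noindent
The same then holds for every basis.

\begin{lemma}\label{CH}
Let $x\in M$ be such that $\limsup_m v(\delta^mx)/m\geq\lambda$. Then
\[v(\delta^mx)\geq v(x)+(m-d+1)\lambda\qquad\text{for all }m\geq0.\]
\end{lemma}

\prf Assume $x\neq0$. Let $l\leq d$ be the least integer for which there is a
relation $\delta^lx=\sum_{i<l}a_i\delta^ix$. The vectors $x_i=\delta^ix$,
$i<l$, form a basis of a subspace $M'$ that is stable under $\delta$. Put
\[\mu=\min_i\frac{v(a_i)}{l-i},\qquad\nu=\min(\mu,\lambda),\qquad
w\Bigl(\sum b_ix_i\Bigr)=\min_i\,(v(b_i)+i\nu).\]
Let $C$ be the $\sF$-\emph{linear} endomorphism of $M'$ with $Cx_i=\delta x_i$.
For $y=\sum b_ix_i$ we have $\delta y-Cy=\sum\delta(b_i)(x_i+Cx_i)$. Hence
\begin{equation}\label{companion}
w(Cy)\geq w(y)+\nu,\qquad w(\delta y-Cy)\geq w(y)+\lambda+\min(0,\nu).
\end{equation}

Suppose that $\mu<\lambda$. Then $\nu=\mu<\lambda+\min(0,\mu)$, and
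\eqref{companion} gives $w(\delta^mx-C^mx)>m\mu$ by induction on $m$. Extend
$v$ to an algebraic closure of $\sF$. The polynomial $X^l-\sum a_iX^i$ has a
root $\xi$ of valuation $\mu$. If $C^mx=\sum b_ix_i$, then
$\xi^m=\sum b_i\xi^i$, so that $w(C^mx)\leq m\mu$. Therefore
$w(\delta^mx)\leq m\mu$ for all $m$. By $(*)$, $v$ and $w$ differ by a bounded
amount on $M'\setminus\{0\}$. This contradicts the hypothesis on $x$.

So $\nu=\lambda$, and \eqref{companion} gives $w(\delta^mx)\geq m\lambda$.
This means that $\delta^mx=\sum b_ix_i$ with
$v(b_i)\geq(m-i)\lambda\geq(m-d+1)\lambda$. Since $\gamma$ is an isometry, we
also have $v(x_i)\geq v(x)$.\qed

\section{Ramification of unipotent representations}\label{s3}

\subsection{The operator $\psi$}\label{psi}
Every $x\in E^s$ can be written uniquely as
\[x=\sum_{i=0}^{p-1}(1+t)^i\phi(\psi_ix),\qquad\psi_ix\in E^s.\]
The additive maps $\psi_i$ commute with $H$, and so preserve each $E_a$. The
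map $\psi=\psi_0$ commutes with $G$, and $\psi\phi=1$. We need an explicit
version of the estimates of \cite{He}, \cite{CC}.

\begin{lemma}\label{TS}
Let $a\geq1$ and $x\in E_a$. Let $\gamma\in G^{a+2}$ satisfy
$\chi(\gamma)=1+p^{a+2}$.

a) $v(\phi\psi_ix)\geq v(x)-(p-1)p^{a+2}$ for all $i$.

b) If $\psi x=0$, then $v(x)\geq v(\gamma x-x)-p^{a+3}$.

c) Modulo $(\phi-1)E_a$, the element $x$ is a sum $x'+x''$ of elements of
$E_a$ with $\psi x'=0$ and $v(x'')\geq-p^{a+3}$.
\end{lemma}

\prf By \ref{gain}, $\gamma-1$ raises valuations by at least
$\lambda=p^{a+2}-p^a$ on $E_a$. On $\phi(E_a)$ it therefore raises them by at
least $p\lambda>(p-1)p^{a+2}$. So a) follows from \ref{vandermonde}.

Put $x_i=\psi_ix$. Then $\psi_i(\gamma x-x)=(1+t)^{ip^{a+1}}\gamma x_i-x_i$.
For $i\neq0$ this has valuation exactly $v(x_i)+p^{a+1}$, because
$\lambda>p^{a+1}$. Applying a) to $\gamma x-x$ gives b).

For c), note that $x\equiv(x-\phi\psi x)+\psi x$ modulo $(\phi-1)E_a$, and that
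$\psi$ kills $x-\phi\psi x$. By iteration we may take $x''=\psi^lx$ for any
$l$. By a), $v(\psi^lx)\geq p^{-l}v(x)-p^{a+2}$.\qed

\subsection{The upper bound}

\begin{thm}\label{unip}
Let $a\geq1$ and $j\geq0$ be integers, and let $W$ be a finite-dimensional
representation of $G$ over $\F_p$. Suppose that there is a $G^a$-stable
filtration $W=W^0\supset\dots\supset W^m=0$, with $m\leq p^j$, such that $G^a$
acts trivially on the graded pieces. Then $G^{a+j+10}$ acts trivially on $W$.
\end{thm}

\prf Choose a basis adapted to the filtration, and assign the degree $l$ to the
basis vectors in $W^l\setminus W^{l+1}$. Call a matrix homogeneous of degree
$i$ if it raises degrees by exactly $i$. Let $\sN$ be the algebraic group of
the matrices $1+X_1+\dots+X_{m-1}$, with $X_i$ homogeneous of degree $i$. The
image of $G^a$ lies in $\sN(\F_p)$. Take $\gamma$ as in \ref{TS}, and put
$\theta=p^{a+3}$ and $\kappa=3\theta$.

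\medskip
1) \emph{Choice of a period matrix.} The group $\sN$ is an iterated extension
of additive groups. So there is $U\in\sN(E^s)$ with $g\cdot U=U$ for
$g\in H\cap G^a$. The matrices
\[P=U^{-1}\phi(U)=1+\sum P_i,\qquad Q=U^{-1}(\gamma\cdot U)=1+\sum Q_i\]
lie in $\sN(E_a)$ and satisfy $P\phi(Q)=Q\gamma(P)$. Let $B$ be homogeneous of
degree $i$, with entries in $E_a$. Replacing $U$ by $U(1+B)$ adds $\phi(B)-B$
to $P_i$ and leaves $P_1,\dots,P_{i-1}$ unchanged. By \ref{TS}.c), applied for
$i=1,2,\dots$ in turn, we may thus assume that
\[P_i=P_i'+P_i'',\qquad\psi P_i'=0,\qquad v(P_i'')\geq-\theta.\]

2) \emph{The poles grow linearly.} We show by induction on $i$ that
\begin{equation}\label{linear}
v(P_i)\geq-(2i-1)\kappa,\qquad v(\phi Q_i)\geq-(2i-1)\kappa.
\end{equation}
The second inequality implies the same bound for $Q_i$. In degree $i$, the
relation between $P$ and $Q$ reads
\begin{equation}\label{degree}
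(\gamma-1)P_i'=(\phi-1)Q_i+S,
\end{equation}
where
\[S=\sum_{0<l<i}\bigl(P_l\,\phi(Q_{i-l})-Q_l\,\gamma(P_{i-l})\bigr)
-(\gamma-1)P_i''.\]
By induction, $v(S)\geq-s$ with $s=(2i-2)\kappa+\theta$. Applying $\phi\psi$ to
\eqref{degree} gives $\phi Q_i=\phi\psi(Q_i-S)$. By \ref{TS}.a),
\[p\,v(Q_i)\geq\min(v(Q_i),-s)-\theta.\]
So either $v(\phi Q_i)\geq-s-\theta$, or
$v(\phi Q_i)\geq-p\theta/(p-1)\geq-2\theta$. As $s\geq\theta$, the first bound
holds in both cases. Now \eqref{degree} and \ref{TS}.b) give
$v(P_i')\geq-s-2\theta=-(2i-1)\kappa$. This proves \eqref{linear}.

Put $b=a+j+6$. Expanding $P^{-1}$ as a geometric series, we find
$v(P^{\pm1})\geq-2m\kappa\geq-p^b$. By \ref{criterion}, $v(U)\geq-p^b$.

\medskip
3) \emph{The powers of $\gamma$.} Put $\lambda=p^{a+2}-p^a$ and
$\mu=2\kappa+\lambda$, so that $m\mu\leq7m\theta\leq p^b$. For a column vector
$y=(y_l)$ over $E_a$, put
\[w(Uy)=\min_l\,(v(y_l)+\mu\deg l),\]
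where $\deg l$ is the degree of the $l$-th basis vector. We have
\[(\gamma-1)\cdot Uy=U\bigl((Q-1)\gamma(y)+\gamma(y)-y\bigr).\]
So \eqref{linear} and \ref{gain} show that $\gamma-1$ raises $w$ by at least
$\lambda$. Put $n=b+4$ and $q=p^{n-a-2}$. Then $\chi(\gamma^q)$ generates
$1+p^n\Z_p$, and $q\lambda=(p^2-1)p^{b+2}\geq12p^b$. Since
$\gamma^q-1=(\gamma-1)^q$,
\[v(\gamma^q\cdot U-U)\geq v(U)+q\lambda-m\mu>p^b.\]
By \ref{criterion}, the group $G^n=G^{a+j+10}$ acts trivially on $W$.\qed

\begin{cor}\label{residual}
Let $n\geq\log_pd+11$ be an integer. Then $G^n$ acts trivially on every
representation of $G$ of dimension $d$ over a finite field of characteristic
$p$. It is contained in every open subgroup of $G$ of index $d$.
\end{cor}

Indeed $G^1$ is a pro-$p$ group, so \ref{unip} applies with $a=1$ and $m=d$.
The second assertion is the case of a permutation representation.\qed

\section{A descent theorem for congruences}\label{s4}

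\subsection{Statement}
Let $\F$ be a finite field of characteristic $p$, and let $(V,\rho)$ be a
representation of $G$ on a free $\F[[T]]$-module of rank $d\geq1$. Put
$V_i=V/T^iV$. Let $N(n)$ be the supremum of the integers $i\geq0$ such that
$G^n$ acts trivially on $V_i$. This is the $T$-adic valuation of the ideal
$I_n$, and it may be infinite.

\begin{thm}\label{descent}
For all integers $n\geq1$ and $s\geq\log_pd$,
\[N(s+22)\geq p^{s-n}N(n).\]
\end{thm}

The case of interest is $s<n$, where the conclusion concerns a group that may
be much larger than $G^n$.

\subsection{Setting}\label{setting}
We may assume that $N(n)\geq1$. Fix an integer $N$ with $1\leq N\leq N(n)$, and
put
\[\alpha=p^{n+14}/N,\qquad\tau=2\alpha.\]
Let $a(i)$ be the least integer $a\geq1$ such that $G^a$ acts trivially on
$V_i$. For $i\geq N$, apply \ref{unip} to the filtration of $V_i$ by the powers
of $T^N$, with $j=\lceil\log_p(i/N)\rceil$. This gives
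\begin{equation}\label{growth}
p^{a(i)+3}\leq\alpha i\qquad(i\geq N).
\end{equation}

For $f=\sum f_iT^i\in E^s[[T]]$ and $c>0$, put $v_c(f)=\inf_i(v(f_i)+ci)$. We
let $G$, $\phi$ and the $\psi_l$ act on the coefficients $f_i$. Then
\[v_{pc}(\phi f)=p\,v_c(f),\qquad v_{pc}(f)\geq v_c(f).\]
Let $\sB$ be the ring of those $f$ for which $v_\alpha(f)>-\infty$, and put
$\sA=\sB^H=\sB\cap E[[T]]$. On $\sB$ the function $v_\tau$ is a Gauss
valuation. In particular it is multiplicative, and it extends to $\Frac\sB$.

By choosing an $\F_p[[T]]$-basis of $V$, we extend $v_c$, $\phi$ and $\psi_l$
to $V\otimes_{\F_p[[T]]}E^s[[T]]$. The action $g\cdot x=\rho(g)g(x)$ preserves
each $v_c$. Put
\[\sD=(V\otimes_{\F_p[[T]]}\sB)^H.\]
The group $G$ acts on $\sD$ through $\chi$. If $x\in\sD$, the coefficients of
$x\bmod T^i$ lie in $E_{a(i)}$.

\subsection{Proof of the theorem}
There are five steps. In the first two, the constants implied by $O(1)$ depend
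on $V$ and on the vector considered, and we have no control over them. Steps 3)
and 4) remove them.

\medskip
1) \emph{The module $\sD$ is stable under the $\psi_l$, and it maps onto
$D(V_M)$ for every $M\geq1$.}

Let $x\in\sD$, and let $f_i$ be the coefficient of $T^i$ in one of its
coordinates. By \ref{TS}.a) and \eqref{growth},
\[p\,v(\psi_lf_i)\geq v(f_i)-p^{a(i+1)+3}\geq-2\alpha i-O(1).\]
As $p\geq2$, this shows that $\psi_lx\in\sD$.

For surjectivity we average against elements of trace one, as in Tate's
computation of Galois cohomology \cite{Ta}. Let $y\in D(V_i)$. Let $E'/E$ be
the extension cut out by the action of $H$ on $V_{2i}$. By \eqref{herbrand},
there is $z\in E'$ of trace $1$ with $v(z)\geq-p^{a(2i)}$. Lift $y$ to
$\tilde y\in V_{2i}\otimes E'$ by taking the new coefficients to be zero. Then
\[y'=\sum_{g\in\Gal(E'/E)}g\cdot(z\tilde y)\]
lies in $D(V_{2i})$, lifts $y$, and satisfies $v(y')\geq v(y)-p^{a(2i)}$.

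Start from an element of $D(V_M)$, repeat this construction, and pass to the
$T$-adic limit. We obtain an $H$-invariant lift. For $2^{l-1}M\leq i<2^lM$, its
coefficients of $T^i$ have valuation at least
\[-\sum_{j=1}^{l}p^{a(2^jM)}-O(1)\geq-4p^{-3}\alpha i-O(1),\]
by \eqref{growth}. So the lift lies in $\sD$.

\medskip
2) \emph{Let $x\in\sD$. As $l\to\infty$, we have for $g\in G^{l+2}$}
\begin{equation}\label{asymptotic}
v_\tau(g\cdot x-x)\geq(p^2-1)p^l-O(1).
\end{equation}

Put $i=\lfloor p^{l+3}/\alpha\rfloor$. For large $l$ we have $i\geq N$, and
then $a(i)\leq l$ by \eqref{growth}. Write $x=x'+x''$, where $x'$ collects the
terms of degree $<i$ in $T$. Then
\[g\cdot x-x=(\rho(g)-1)g(x')+(g(x')-x')+(g\cdot x''-x'').\]
Since $\rho(g)\equiv1\bmod T^i$, the first term has $v_\tau\geq\tau i+v_\tau(x)$.
The coefficients of $x'$ lie in $E_l$, so by \ref{gain} the second term has
$v_\tau\geq p^{l+2}-p^l+v_\tau(x)$. The third has
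$v_\tau\geq\alpha i+v_\alpha(x)$. As $\alpha i=p^{l+3}-O(1)$, this proves
\eqref{asymptotic}.

\medskip
3) Fix $\gamma\in G^2$ with $\chi(\gamma)=1+p^2$, and put $\delta=\gamma-1$.
\emph{We claim that}
\begin{equation}\label{exact}
v_\tau(\delta^mx)\geq v_\tau(x)+(m-d+1)(p^2-1)\qquad(x\in\sD,\ m\geq0).
\end{equation}

The algebra $\F\otimes_{\F_p}k$ is a product of copies of $k$, indexed by the
embeddings $\sigma:\F\to k$. Accordingly $V\otimes\sB$ is a direct sum of
copies of $\sB^d$, and $g$ acts on the copy of index $\sigma$ by
$x\mapsto\sigma(\rho(g))\,g(x)$. The change of coordinates is given by an
invertible matrix over $k[[T]]$, so it preserves $v_\tau$. We may therefore
treat each summand $\sD_\sigma\subset\sB^d$ of $\sD$ separately.

By 1), there are $e_1,\dots,e_d\in\sD_\sigma$ whose determinant $\Delta$ is
nonzero modulo $T$. The group $G^n$ acts trivially modulo $T^N$ on
$(\det V)^{-1}$, so 1) applies to this character with the same ring $\sB$. It
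gives a nonzero $\omega\in\sB$ such that $\omega\det(x_1,\dots,x_d)$ is
invariant under $H$, and hence lies in $\sA$, for all
$x_1,\dots,x_d\in\sD_\sigma$. Put $\sF=\Frac\sA$. By Cramer's rule,
$e_1,\dots,e_d$ is an $\sF$-basis of the subspace $\sF\sD_\sigma$ of
$(\Frac\sB)^d$. Condition $(*)$ holds for this basis, because $\Delta\neq0$.

We have $\gamma t-t=(1+t)t^{p^2}$. So $\delta$ raises $v_\tau$ by at least
$\lambda=p^2-1$ on $\sA$, and therefore on $\sF$. Finally
$\delta^{p^l}=\gamma^{p^l}-1$, and $\gamma^{p^l}$ acts on $\sD$ like an element
of $G^{l+2}$. By \eqref{asymptotic}, every $x\in\sD_\sigma$ satisfies the
hypothesis of \ref{CH}. This proves \eqref{exact}.

\medskip
4) Let $s\geq\log_pd$ be an integer, and put $\beta=p^{s+4}$. \emph{We claim
that}
\begin{equation}\label{contraction}
v_\tau(\psi_lx)+\beta\geq\frac{v_\tau(x)+\beta}{p}\qquad(x\in\sD,\ 0\leq l<p),
\end{equation}
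\emph{and that every $\bar x\in D(V_M)$ has a lift $x\in\sD$ with
$v_\tau(x)\geq v(\bar x)-2\beta$.}

Put $\gamma_1=\gamma^{p^{s+2}}$, so that $\chi(\gamma_1)$ generates
$1+p^{s+4}\Z_p$. By \eqref{exact}, $\gamma_1-1$ raises $v_\tau$ on $\sD$ by at
least
\[(p^{s+2}-d+1)(p^2-1)>p^s(p^2-1)^2>(p-1)p^{s+3}.\]
On $\phi(\sD)$ it thus raises $v_{p\tau}$ by more than $(p-1)\beta$. Apply
\ref{vandermonde} to $\gamma_1$ and to the vectors $\phi\psi_lx$, in the space
of elements of $V\otimes E^s[[T]]$ with $v_{p\tau}>-\infty$. We obtain
\[p\,v_\tau(\psi_lx)=v_{p\tau}(\phi\psi_lx)\geq v_{p\tau}(x)-(p-1)\beta
\geq v_\tau(x)-(p-1)\beta,\]
which is \eqref{contraction}.

By 1), the map $\sD\to D(V_M)$ has an $E$-linear section $\iota$. The space
$D(V_M)$ is finite-dimensional over the complete field $E$, so there is a
constant $C$ with $v_\tau(\iota y)\geq v(y)-C$ for all $y$. For every $j$, the
element $x=\psi^j\iota(\phi^j\bar x)$ of $\sD$ lifts $\bar x$. By
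\eqref{contraction},
\[v_\tau(x)+\beta\geq p^{-j}\bigl(p^jv(\bar x)-C+\beta\bigr).\]
It suffices to take $j$ large.

\medskip
5) \emph{If $\tau(M-1)\leq\beta$, then $G^{s+11}$ acts trivially on $V_M$.}

Under this condition, $v(x\bmod T^M)\geq v_\tau(x)-\beta$ for all $x\in\sD$.
Let $D^+$ be the $k[[t]]$-lattice formed by the $\bar x\in D(V_M)$ with
$v(\bar x)\geq0$. Lift such an $\bar x$ to $x\in\sD$ with
$v_\tau(x)\geq-2\beta$. Apply \eqref{contraction} and \eqref{exact} to $x$, and
reduce modulo $T^M$. This gives
\begin{equation}\label{lattice}
v(\psi_l\bar x)\geq-3\beta,\qquad
v(\delta^m\bar x)\geq(m-d+1)(p^2-1)-3\beta.
\end{equation}

View $V_M$ as a representation over $\F_p$. Let $U$ be a matrix whose columns
form a basis of $D^+$, and put $P=U^{-1}\phi(U)$. Since $\phi(D^+)\subset D^+$,
we have $v(P)\geq0$. The first inequality of \eqref{lattice} shows that $D^+$
lies in the $k[[t]]$-span of $t^{-3p\beta}\phi(D^+)$. Hence
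$v(P^{-1})\geq-3p\beta\geq-p^{s+7}$. The second inequality, with $m=p^{s+9}$,
shows that $v(\gamma^m\cdot U-U)>p^{s+7}$; and $\chi(\gamma^m)$ generates
$1+p^{s+11}\Z_p$. So \ref{criterion} applies with $a=1$ and $b=s+7$, and
$G^{s+11}$ acts trivially on $V_M$.

\medskip
To conclude, apply 5) with $s+11$ in place of $s$. The condition on $M$ becomes
$M-1\leq p^{s+1-n}N/2$, which holds for $M=\lfloor p^{s-n}N\rfloor+1$. Thus
$N(s+22)\geq p^{s-n}N$ for every positive integer $N\leq N(n)$.\qed

\section{Sen's theorem in characteristic $p$}\label{s5}

\subsection{Proof of the main theorems}
We return to the notation of the introduction. To pass from $\F[[T]]$ to a
general ring we use the curve criterion for integral dependence, in the
following form.

\begin{lemma}\label{arcs}
Let $J$ be an ideal of $S=\F[[x_1,\dots,x_r]]$, and suppose that $f\in S$ is
not in the integral closure $\overline J$. Then there are a finite extension
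$\F'/\F$ and a local homomorphism $\eta:S\to\F'[[T]]$ with
$\eta(f)\notin\eta(J)\F'[[T]]$.
\end{lemma}

\prf If $f$ is a unit, take for $\eta$ the residue map. Otherwise, consider the
domain $B=S[J/f]$. The ideal of $B$ generated by $J/f$ is proper, since
$f\notin\overline J$. The quotient of $B$ by this ideal is a quotient of $S$.
So $J/f$ and the $x_i$ lie in a maximal ideal with residue field $\F$. In the
completion $\hat B$ at this ideal, $f$ is neither a unit nor nilpotent. Hence
there is a prime $\mathfrak p$ with $f\notin\mathfrak p$ and
$\dim\hat B/\mathfrak p=1$. The normalization of $\hat B/\mathfrak p$ has the
form $\F'[[T]]$. In this ring $f\neq0$, and the image of $J$ lies in $(Tf)$.\qed

\noindent{\bf Proof of Theorem \ref{main}.}
We may assume that $k$ is algebraically closed. Then $G_K$ has index $e$ in
$G$. By \ref{residual}, the groups $G^{n+j}$ lie in $G_K$. They are normal in
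$G$, so the ideals $I_{n+j}$ do not change when $\rho$ is replaced by the
induced representation of $G$, which has rank $de$. We may thus assume that
$K=K_0$.

For the second inclusion we may assume that $j\geq10$; put $m=p^{j-10}$. For
each $N$, filter the finite module $W=(R/(I_n^m+\m^N))^d$ by the submodules
$I_n^iW$. The group $G^n$ acts trivially on the graded pieces. By \ref{unip},
$I_{n+j}\subset I_n^m+\m^N$. Now let $N$ tend to infinity.

For the first inclusion, write $R$ as a quotient of $S=\F[[x_1,\dots,x_r]]$.
Since $k$ is algebraically closed, $G$ has cohomological dimension at most $1$,
and so is a projective profinite group \cite[II.3.3, I.5.9]{SeCG}. Hence $\rho$
lifts to $\GL_d(S)$. The formation of the ideals $I_n$ commutes with change of
coefficients, so we may assume that $R=S$.

Let $\eta:S\to\F'[[T]]$ be a local homomorphism. Apply \ref{descent} to
$\eta\circ\rho$, with $s=n-22$ and with $n+j$ in place of $n$. It gives
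$p^{j+22}N(n)\geq N(n+j)$. By \ref{arcs},
\[I_n^{\,p^{j+22}}\subset\overline{I_{n+j}}.\]
By the Brian\c con--Skoda theorem \cite{LT}, every ideal $J$ of a regular local
ring of dimension $r\geq1$ satisfies $\overline{J^r}\subset J$. In particular
$(\overline J)^r\subset J$, and the result follows.\qed

\noindent{\bf Proof of Theorem \ref{gap}.}
For $n\geq n_0$ we have $G^n=G_K^{\Psi(n)}$, where
$\Psi(n)=\Psi_{K/K_0}(n)=en-c_K$. If $I_{n_0}$ is nilpotent, the second
inclusion of \ref{main} shows that $I_n=0$ for large $n$. If moreover $R$ is
reduced, then already $I_{n_0}=0$. This proves the first assertion.

Now let $f\in I_{n_0}$ be an element that is not nilpotent. By \ref{residual},
applied to the induced representation, $I_{n_0}\subset\m$. Choose a prime
$\mathfrak p$ with $f\notin\mathfrak p$ and $\dim R/\mathfrak p=1$, and let $c$
be the valuation of $f$ in the normalization of $R/\mathfrak p$. By \ref{main},
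\[I_{n_0+j}\subset\m^N\ \text{ if } N\leq p^{j-10},\qquad
I_{n_0+j}\not\subset\m^N\ \text{ if } N>c\,r\,p^{j+22}.\]
So the least $n\geq n_0$ with $I_n\subset\m^N$ is $\log_pN+O(1)$, and
$u_N=e\log_pN+O(1)$.

Let $e_N$ be the ramification index of $K_N/K$ and $l_N$ its last lower break.
The formula for the different in terms of ramification groups gives
\[e\,v_p(\mathfrak d_{K_N/K})=u_N+1-(l_N+1)/e_N,\]
and $l_N\leq e\,e_N/(p-1)$ \cite[IV, \S1, Prop.~4 and \S2, Exercise~3]{SeCL}.
Hence $e\,v_p(\mathfrak d_{K_N/K})=u_N+O(1)$.\qed

\subsection{Consequences}
When the image is large, the theorem describes the ramification groups
themselves. Write $\SL_d(R,J)$ for the principal congruence subgroup of level
$J$.

\begin{cor}
Suppose that $\rho(G_K)=\SL_d(R)$ and $p\nmid d$, and that either $d\geq3$, or
$d=2$ and $p\geq5$. Put $I=I_{n_0}$. Then for all $j\geq10$,
\[\SL_d\bigl(R,I^{\,rp^{j+22}}\bigr)\subset\rho(G^{n_0+j})\subset
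\SL_d\bigl(R,I^{\,p^{j-10}}\bigr).\]
\end{cor}

\prf Under these hypotheses, a normal subgroup of $\SL_d(R)$ contains
$\SL_d(R,J)$, where $J$ is the smallest ideal modulo which the subgroup is
scalar \cite{Kl}. The normal subgroup $\rho(G^n)$ is pro-$p$, and the scalars
of determinant $1$ have order dividing $d$. So for this subgroup $J=I_n$, and
$\rho(G^n)=\SL_d(R,I_n)$.\qed

\begin{cor}\label{global}
Let $F$ be a number field, and let $\rho:G_F\to\GL_d(R)$ be unramified outside
a finite set. Let $F_N$ be the field cut out by $\rho\bmod\m^N$. Let $\Sigma$
be the set of places $w\mid p$ at which the ramification of $\rho$ is
unbounded, and put
\[\vartheta=\sum_{w\in\Sigma}\frac{[F_w:\Q_p]}{[F:\Q]}.\]
Then the root discriminant of $F_N$ lies between two positive constant
multiples of $N^\vartheta$.
\end{cor}

\prf The logarithm of the root discriminant of $F_N$ is that of $F$, plus a sum
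over the finite places $w$ of $F$. If $w$ lies above $\ell$, its contribution
is $\log\ell\cdot[F_w:\Q_\ell]/[F:\Q]$ times the valuation $v_\ell$ of the
local different of $F_N/F$. For $\ell\neq p$ this is bounded, because $F_N/F_1$
is a $p$-extension and so is tame above $w$. For $\ell=p$ use \ref{gap}.\qed

Because artinian coefficients are allowed, the theorem also applies to
$p$-adic representations. Let $\sO$ be the ring of integers of a finite
extension of $\Q_p$, as ramified as one likes, and let $\rho:G_K\to\GL_d(\sO)$.
Define the ideals $I_n\subset\sO$ as before, and put
$\nu(n)=\min(1,v_p(I_n))$.

\begin{cor}
For $n\geq n_0$ and $j\geq0$,
\[\min\bigl(1,p^{j-10}\nu(n)\bigr)\leq\nu(n+j)\leq p^{j+22}\nu(n).\]
If $p>2$ and $\rho$ is semistable with Hodge--Tate weights in $[0,h]$, where
$h\geq1$, then $\nu(n_0)\geq p^{-27}/h$.
\end{cor}

\prf The first assertion is \ref{main} for $R=\sO/p$ and $r=1$. In the
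semistable case, $G_K^u$ acts trivially modulo $p$ for $u>e(\log_ph+3)$, by
\cite[Theorem~1.1]{CL}. So $\nu(n_0+j)=1$ for $j=\lceil\log_ph\rceil+4$.\qed

\subsection{Examples}\label{examples}
1) \emph{The factor $r$ is needed.} Let $p$ be odd and let $K$ be unramified of
degree $r$ over $\Q_p$. Class field theory gives characters
$\chi_1,\dots,\chi_r:G_K\to\Z_p$ which together map $G^n$ onto $p^{n-1}\Z_p^r$
for every $n\geq1$. Take $R=\F_p[[x_1,\dots,x_r]]$ and
$\rho=\prod(1+x_i)^{\chi_i}$. Then $I_n$ is generated by the $x_i^{p^{n-1}}$.
So $I_n^m\subset I_{n+j}$ if and only if $m>r(p^j-1)$.

\medskip
2) \emph{The term $\log_pd$ is needed.} Take $K=\Q_p$ and $R=\F_p[[T]]$, and
let $\rho$ be the regular representation of $\Gal(\Q_p(\mu_{p^{n+1}})/\Q_p)$,
with $n\geq1$. Its rank satisfies $n>\log_pd-1$. Here $I_n=R$ and $I_{n+1}=0$.

\medskip
3) \emph{Inertia can have infinite image and bounded ramification.} Let $p$ be
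odd, and let $\bar\rho$ be the representation of $G_{\Q_p}$ on the $p$-torsion
of an elliptic curve with good supersingular reduction. Its flat deformations
with cyclotomic determinant are parametrized by a ring $\Z_p[[T]]$ \cite{Ra}.
Let $\rho$ be the reduction modulo $p$ of the universal one. Each
$\rho\bmod T^N$ comes from a finite flat group scheme killed by $p$, so the
ramification is bounded \cite{Fo}.

Suppose that inertia had finite image. A power of Frobenius would then
centralize the image of $\rho$. It would be scalar, as $\bar\rho$ is absolutely
irreducible, and of finite order, as $\det\rho$ is. So $\rho$ would have finite
image, and its traces would lie in $\F_p$. This is impossible, because the
traces generate $\F_p[[T]]$ topologically.

\appendix

\section{Fontaine's bound for $\phi$-modules}

\subsection{}
The following statement is well known; see \cite{CL} for closely related
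arguments. We include a proof because we need a bound that does not depend on
the dimension.

Let $F=k((t))$, with $k$ algebraically closed and $v(t)=1$. Let $L/F$ be a
finite Galois extension and let $\mu>0$. Suppose that, for every algebraic
extension $M/F$, the existence of an $\sO_F$-algebra homomorphism
\[\eta:\sO_L\to\sO_M/\{v\geq\mu\}\]
implies that $L$ embeds in $M$ over $F$. Then the upper ramification breaks of
$L/F$ are less than $\mu$. This is Fontaine's criterion
\cite[Proposition~1.5]{Fo}, see also \cite{Yo}. (His numbering exceeds ours by
$1$.)

\begin{prop}\label{fontaine}
Let $\rho:G_F\to\GL_m(\F_p)$ be a representation, and let $U\in\GL_m(F^s)$
satisfy $\rho(g)g(U)=U$ for all $g$. Suppose that $P=U^{-1}\phi(U)$ satisfies
$v(P)\geq0$ and $v(P^{-1})\geq-h$, where $h\geq1$. Then $\rho(G_F^u)=1$ for
$u>ph/(p-1)$.
\end{prop}

\prf The row vectors $x$ over $\bar F$ with $\phi(x)=xP$ form the
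$\F_p$-vector space $\sS$ spanned by the rows of $U$. Their coordinates
generate the field $L$ cut out by $\rho$. If $x\in\sS$ is nonzero, then
$v(x)\leq p\,v(x)\leq v(x)+h$, that is, $0\leq v(x)\leq h/(p-1)$.

Let $\mu>ph/(p-1)$, and let $\eta$ be as above, with $M\subset\bar F$. Given
$x\in\sS$, lift $\eta(x)$ to a row $y$ over $\sO_M$, so that
$v(\phi(y)-yP)\geq\mu$. The map
\[z\mapsto\bigl(\phi(y)-yP+\phi(z)\bigr)P^{-1}\]
is a contraction of the set of rows $z$ over the complete field $F(y)$ with
$v(z)\geq\mu-h$. Its fixed point gives an element $x'=y+z$ of $\sS$ with
coordinates in $M$. Since $\mu-h>h/(p-1)$, it is the only element of $\sS$
that is congruent to $\eta(x)$ modulo $\{v\geq\mu-h\}$. So $x\mapsto x'$ is
additive.

A uniformizer $\pi$ of $L$ satisfies $\pi^{[L:F]}\in t\,\sO_L^\times$, and
$\mu>1$. It follows that $\eta$ preserves all valuations less than $\mu$. If
$x'=0$, we therefore have $v(x)\geq\mu-h$, and so $x=0$. Thus $x\mapsto x'$ is
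a bijection of $\sS$, and $L\subset M$. We conclude by Fontaine's
criterion.\qed

\begin{thebibliography}{99}

\bibitem{Be} R. Bellovin, \emph{Galois representations over pseudorigid
spaces}, J. Th\'eor. Nombres Bordeaux 35 (2023).

\bibitem{Bo} N. Boston, \emph{Some cases of the Fontaine--Mazur conjecture,
II}, J. Number Theory 75 (1999).

\bibitem{CL} X. Caruso, T. Liu, \emph{Some bounds for ramification of
$p^n$-torsion semi-stable representations}, J. Algebra 325 (2011).

\bibitem{CC} F. Cherbonnier, P. Colmez, \emph{Repr\'esentations $p$-adiques
surconvergentes}, Invent. Math. 133 (1998).

\bibitem{CD} G. Christol, B. Dwork, \emph{Modules diff\'erentiels sur des
couronnes}, Ann. Inst. Fourier 44 (1994).

\bibitem{Cou} P. \v{C}oupek, \emph{Ramification bounds via Wach modules and
$q$-crystalline cohomology}, arXiv:2410.23453.

\bibitem{DR} B. Dwork, P. Robba, \emph{Effective $p$-adic bounds for solutions
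of homogeneous linear differential equations}, Trans. Amer. Math. Soc. 259
(1980).

\bibitem{EG} M. Emerton, T. Gee, \emph{Moduli stacks of \'etale
$(\phi,\Gamma)$-modules and the existence of crystalline lifts}, Ann. of Math.
Studies 215, Princeton, 2023.

\bibitem{Fo} J.-M. Fontaine, \emph{Il n'y a pas de vari\'et\'e ab\'elienne sur
$\Z$}, Invent. Math. 81 (1985).

\bibitem{HM} F. Hajir, C. Maire, \emph{Extensions of number fields with wild
ramification of bounded depth}, Int. Math. Res. Not. (2002), no.~13.

\bibitem{He} L. Herr, \emph{Sur la cohomologie galoisienne des corps
$p$-adiques}, Bull. Soc. Math. France 126 (1998).

\bibitem{Kl} W. Klingenberg, \emph{Lineare Gruppen \"uber lokalen Ringen},
Amer. J. Math. 83 (1961).

\bibitem{KM} J. Kramer-Miller, \emph{The monodromy of unit-root
$F$-isocrystals with geometric origin}, Compos. Math. 158 (2022).

\bibitem{LT} J. Lipman, B. Teissier, \emph{Pseudo-rational local rings and a
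theorem of Brian\c con--Skoda about integral closures of ideals}, Michigan
Math. J. 28 (1981).

\bibitem{Po} G. Porat, \emph{Overconvergence of \'etale
$(\phi,\Gamma)$-modules in families}, preprint, 2022.

\bibitem{Ra} R. Ramakrishna, \emph{On a variation of Mazur's deformation
functor}, Compositio Math. 87 (1993).

\bibitem{Sen} S. Sen, \emph{Ramification in $p$-adic Lie extensions}, Invent.
Math. 17 (1972).

\bibitem{SeCL} J.-P. Serre, \emph{Corps locaux}, 2nd ed., Hermann, 1968.

\bibitem{SeCG} J.-P. Serre, \emph{Cohomologie galoisienne}, 5th ed., Lecture
Notes in Math. 5, Springer, 1994.

\bibitem{SeP} J.-P. Serre, \emph{Sur les groupes de Galois attach\'es aux
groupes $p$-divisibles}, Proc. Conf. Local Fields (Driebergen, 1966), Springer,
1967.

\bibitem{Ta} J. Tate, \emph{$p$-divisible groups}, Proc. Conf. Local Fields
(Driebergen, 1966), Springer, 1967.

\bibitem{Wi} J.-P. Wintenberger, \emph{Le corps des normes de certaines
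extensions infinies de corps locaux; applications}, Ann. Sci. \'Ecole Norm.
Sup. 16 (1983).

\bibitem{Yo} M. Yoshida, \emph{Ramification of local fields and Fontaine's
property $(P_m)$}, J. Math. Sci. Univ. Tokyo 17 (2010).

\end{thebibliography}

\end{document}
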